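\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Div}{div}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem*{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{Stabilized Symplectic Embeddings of Polydiscs with Many Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symplectic embeddings between stabilized polydiscs with any number $k$ of bounded factors. We give a new construction and a matching obstruction on each factor of the target. Together they decide which stabilized polydiscs embed into a stabilized cube, and the obstruction proves a conjecture of Schlenk in every dimension. Our main theorem contains the known classification for $k=2$. For $k\geq3$ and arbitrary targets, some cases remain open.
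\end{abstract}

\maketitle

\section{Introduction}\label{intro}

On $\C^n$ we use the polar coordinates $\mu_i=\pi|z_i|^2$ and $\theta_i=\arg(z_i)/2\pi$, in which the standard symplectic form and its primitive are
\[ \omega=\sum_{i=1}^n d\mu_i\wedge d\theta_i,\qquad \lambda=\sum_{i=1}^n\mu_i\,d\theta_i .\]
Let $D(r)\subset\C$ be the closed disc of area $r$ about the origin. A \textit{polydisc} is a product
\[ P(r_1,\dots,r_k)=D(r_1)\times\dots\times D(r_k),\qquad r_1\leq\dots\leq r_k,\]
and it is a \textit{cube} if all the $r_i$ agree. Its product with $\C^{n-k}$, for $n>k$, is a \textit{stabilized polydisc}.

\begin{notation}
As in \cite{Irvine}, we write $U\hookrightarrow V$ when each compact subset of the interior of $U$ embeds symplectically into $V$.
\end{notation}

Irvine \cite{Irvine} settled the embedding problem for two bounded factors: $P(1,x)\times\C^{n-2}\hookrightarrow P(a,b)\times\C^{n-2}$ exactly when $a\geq2$, or $a\geq1$ and $b\geq x$. Our main theorem allows any number of factors.

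\begin{theorem}(Main theorem)
Let $n>k\geq2$, let $1=a_1\leq\dots\leq a_k$ and $b_1\leq\dots\leq b_k$, and consider embeddings
\begin{equation}\label{emb}
P(a_1,\dots,a_k)\times\C^{n-k}\hookrightarrow P(b_1,\dots,b_k)\times\C^{n-k}.
\end{equation}
\begin{itemize}
\item[(i)] If $b_1\geq2$, then (\ref{emb}) exists. In fact $D(1)\times\C^{k}\hookrightarrow D(2)^k\times\C$.
\item[(ii)] If (\ref{emb}) exists, then $b_j\geq\min(a_j,2)$ for every $j$.
\item[(iii)] If (\ref{emb}) exists and $b_j<\min(2,\,1+a_2/2)$ for some $j<k$, then $b_{j+1}\geq a_{j+1}$.
\end{itemize}
\end{theorem}

Each of the $k$ bounds in (ii) is attained, either by inclusion or by (i). The theorem gives a complete answer in the following ranges.

\begin{cor}\label{complete}
Assume that $b_1\geq2$, or $b_k<2$, or $a_k\leq2$, or $b_{k-1}<\min(2,1+a_2/2)$. Then (\ref{emb}) exists if and only if
\begin{itemize}
\item $b_1\geq2$, or
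\item $b_j\geq a_j$ for all $j$.
\end{itemize}
In particular, for all $a_1\leq\dots\leq a_k$ and $n>k$,
\[ P(a_1,\dots,a_k)\times\C^{n-k}\hookrightarrow P(b,\dots,b)\times\C^{n-k}\quad\Longleftrightarrow\quad b\geq\min(a_k,2a_1).\]
\end{cor}

\begin{proof}
Sufficiency is (i) or inclusion. Suppose that (\ref{emb}) exists and $b_1<2$. By (ii), $b_j\geq a_j$ whenever $b_j<2$ or $a_j\leq2$. This leaves only $j=k$ under the last assumption, where (iii) applies. After scaling to $a_1=1$, a cube satisfies one of the first two assumptions.
\end{proof}

When $k=2$ one of the four assumptions always holds, so Corollary \ref{complete} contains Irvine's theorem. For $k\geq3$ we do not obtain the whole classification, and section \ref{remaining} describes what is left.

An embedding of polydiscs can be multiplied by $\C$, so (ii) also applies without stabilization.

\begin{cor}\label{unstable}
If $a_k\leq2a_1$, then $P(a_1,\dots,a_k)\hookrightarrow P(b_1,\dots,b_k)$ if and only if $a_j\leq b_j$ for all $j$.
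\end{cor}

Schlenk conjectured that $P(1,\dots,1,x)$ embeds into a cube of width less than $x$ if and only if $x>2$ (\cite{folding}, Conjecture 3.10). Symplectic folding gives the embeddings for $x>2$, and Hutchings \cite{beyond} proved the conjecture in dimension four. Corollary \ref{unstable} proves it in all dimensions.

Let us compare the main theorem with other earlier work. Guth \cite{Guth} proved (i) with $2$ replaced by a dimensional constant. Hind and Kerman \cite{HK} obtained the constant $2$ for $k=2$; see also \cite{Hind}. Iterating their embedding gives the constant $2^{\lceil\log_2k\rceil}$, whereas (i) shows that the best constant does not depend on $k$. Stabilized embeddings of four-dimensional domains have since been studied with the capacities of \cite{Siegel,MScap}, and McDuff and Siegel \cite{MSscat} solved the problem for ellipsoids into the ball. Faisal \cite{Fell} treats stabilized ellipsoids of higher dimension. In \cite{Fpack} he finds the threshold $2a_1$ in a related problem, that of embedding a polydisc into a product of spheres away from the product of the equators.

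The paper is organized as follows. Sections \ref{punct} and \ref{loops} prove (i). They combine Guth's use of a punctured torus with a neighborhood of Chekanov's tori \cite{Chek}, in such a way that a single disc of area $2$ serves to fold all the other factors in turn. In section \ref{torus} we attach a Laurent polynomial to an embedding by counting holomorphic discs, and we state a formula for the constant terms of its powers. In section \ref{analysis} we show that this formula forces the polynomial to have many variables, and we deduce (ii) and (iii). The formula is proved in section \ref{ctproof}.

\section{A Punctured Torus}\label{punct}

In this section we construct two four-dimensional embeddings and compare them where both are defined.

Let $\psi_s$ be a smooth family of symplectic immersions. The $1$-form $\omega(\partial_s\psi_s,d\psi_s(\cdot))$ on the domain is closed. If it equals $dH_s$, we call the family \textit{exact} and $H_s$ its \textit{Hamiltonian}. When the target is $\C^k$, the period of this form on a loop $\gamma$ is the $s$-derivative of the action $\int_{\psi_s\circ\gamma}\lambda$. For a composition of exact families, the chain rule gives
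\begin{equation}\label{chain}
H_s^{\Phi\circ\psi}=H_s^{\Phi}\circ\psi_s+H_s^{\psi}.
\end{equation}

\begin{definition}
A map $D(1)\times Y\to D(1)\times Y'$ is \emph{equivariant} if it has the form
\[ (z,w)\mapsto(\gamma(\mu,w)z,\ \varphi(\mu,w)),\qquad \mu=\pi|z|^2,\quad|\gamma|=1.\]
\end{definition}

Two equivariant maps that share only the factor $D(1)$ commute with each other.

Fix $\delta>0$. Let $\T=\R/8\delta\Z\times\R/\Z$, with coordinates $(x,\vartheta)$ and form $dx\wedge d\vartheta$. The complement of the point $*=(4\delta,\frac12)$ is covered by an annulus and a punctured annulus,
\[ A=\{|x|\leq3\delta\},\qquad \Pi=\{\delta\leq x\leq7\delta\}\setminus\{*\}.\]
They overlap in the two annuli $A^\pm=\{\delta\leq\pm x\leq3\delta\}$. The symplectic involution $\sigma(x,\vartheta)=(-x,-\vartheta)$ preserves $A$ and $\Pi$, and it exchanges $A^+$ with $A^-$.

\begin{prop}\label{charts}
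There are symplectic embeddings
\[ \Theta\colon D(3)\times A\to\C^2,\qquad \Xi\colon D(1)\times\Pi\to P(1,2+8\delta)\]
with the following properties.
\begin{itemize}
\item[(a)] $\Theta(D(c)\times A)\subset P(c+5\delta,c+5\delta)$ for all $c\leq3$.
\item[(b)] $\Xi$ is equivariant.
\item[(c)] For each sign, the restrictions of $\Theta$ and $\Xi$ to $D(1)\times A^\pm$ are joined by an exact family of symplectic embeddings into $P(2+8\delta,2+8\delta)$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: the map $\Theta$.} Choose a symplectic embedding $(m,\alpha)\colon D(3)\to\R\times(0,1)$ with
\[ 2\delta\leq m(z)\leq\pi|z|^2+3\delta .\]
This is the usual embedding that sends concentric circles to nested, nearly rectangular curves (\cite{Sbook}, \S3.1). For $t\in[0,1]$ define $\Theta_t(z,x,\vartheta)$ by
\[ \mu_1=m-\tfrac{1-t}2x,\quad \mu_2=m+\tfrac{1+t}2x,\quad \theta_1=\tfrac{1+t}2\alpha-\vartheta,\quad \theta_2=\tfrac{1-t}2\alpha+\vartheta .\]
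We use $\Theta=\Theta_0$ on $D(3)\times A$, and the other $\Theta_t$ only on $D(1)\times A^+$. On these domains $\mu_1,\mu_2>0$. We have $\Theta_t^*\lambda=m\,d\alpha+x\,d\vartheta$, so $\Theta_t$ is symplectic. It is injective because the image point determines $x=\mu_2-\mu_1$ and $\alpha\equiv\theta_1+\theta_2$, and then $m$ and $\vartheta$. The bound on $m$ gives (a). Note also that $\Theta\circ(\id\times\sigma)$ is $\Theta$ followed by the exchange of $z_1$ and $z_2$.

\textbf{Step 2: the map $\Xi$.} On the round sphere of area $1$ take cylindrical coordinates $(h,\vartheta)\in[0,1]\times\R/\Z$, with area form $dh\wedge d\vartheta$. The map $\Lambda(h,\vartheta)=\sqrt{h/\pi}\,e^{2\pi i\vartheta}$ is a symplectomorphism from the complement of the pole $h=1$ to the interior of $D(1)$. Let $R_t$, $t\in[0,1]$, be the rotations about a fixed axis that carry $(\frac12,\frac12)$ up its meridian to this pole. For $r\in[0,1]$ set
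\[ \varphi_{r,t}(x,\vartheta)=\sqrt{8\delta+2r}\;\Lambda\circ R_t\left(\frac{x+r}{8\delta+2r},\vartheta\right).\]
This is a symplectic embedding into $D(8\delta+2r)$. It is defined on $\Pi$ when $t=1$, and on $\Pi\cap\{x\leq4\delta\}$ for all $t$.

The image of the circle $\{x=2\delta\}$ has action $2\delta+r$. For $t=1$, the image of $\{x=6\delta\}$ has action $-(2\delta+r)$. These two circles generate $H_1(\Pi)$, so the closed form $\omega(\partial_r\varphi_{r,t},d\varphi_{r,t}(\cdot))$ has integer periods. It is therefore the differential of a unique $\R/\Z$-valued function $G_{r,t}$ vanishing at $(4\delta,0)$. Put
\[ \Xi_t(z,w)=\left(e^{-2\pi iG_{\mu,t}(w)}z,\ \varphi_{\mu,t}(w)\right),\qquad\mu=\pi|z|^2 .\]
This map is smooth, injective and equivariant, and
\[ \Xi_t^*\omega=d\mu\wedge(d\theta-dG)+\left(dx\wedge d\vartheta+d\mu\wedge dG\right)=d\mu\wedge d\theta+dx\wedge d\vartheta .\]
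Let $\Xi=\Xi_1$. On the sphere, $\sigma$ becomes the half turn about the axis through $(\frac12,\frac12)$. Hence $\varphi_{r,1}\circ\sigma=-\varphi_{r,1}$. Since $\sigma$ fixes $(4\delta,0)$, it follows that $G_{r,1}\circ\sigma=G_{r,1}$. So $\Xi\circ(\id\times\sigma)$ is $\Xi$ followed by $z_2\mapsto-z_2$.

\textbf{Step 3: the family over $A^+$.} We have $G_{r,0}=\vartheta$, so that
\[ \Xi_0(z,x,\vartheta)=\left(e^{-2\pi i\vartheta}z,\ \sqrt{(\mu+x)/\pi}\;e^{2\pi i\vartheta}\right).\]
This formula defines an embedding of all of $\C\times A^+$, with $\Xi_0^*\lambda=\mu\,d\theta+x\,d\vartheta$. Moreover $\Theta_1=\Xi_0\circ(\iota\times\id)$, where $\iota\colon D(1)\to D(1+3\delta)$ sends $z$ to the point with polar coordinates $(m(z),\alpha(z))$. By Moser's argument in dimension two, $\iota$ is joined to the inclusion by symplectic embeddings $\iota_t\colon D(1)\to D(1+4\delta)$.

Concatenate the three families $\Theta_t$, $\Xi_0\circ(\iota_t\times\id)$ and $\Xi_t$. The result joins $\Theta$ to $\Xi$ within $P(2+8\delta,2+8\delta)$. It is exact, because the image of the circle $\{z=0,\ x=2\delta\}$ has action $2\delta$ throughout.

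\textbf{Step 4: the family over $A^-$.} Precompose the family of step 3 with $\id\times\sigma$. By the symmetries noted above, its endpoints differ from $\Theta$ and $\Xi$ by the exchange of coordinates and by $z_2\mapsto-z_2$, respectively. The second map is undone by rotating $z_2$. The first is undone by a path in $U(2)$. This path keeps $\Theta(D(1)\times A)$ inside the ball $\{\mu_1+\mu_2\leq2+6\delta\}$, and so inside the target.
\end{proof}

\section{Loops of Immersions}\label{loops}

We now use the stabilizing factor $\C$ to remove the double points of an immersion. In this section $K$ is a compact convex domain, so every family of symplectic immersions of $K$ is exact.

\begin{definition}
A loop $\psi_s$, $s\in\R/\Z$, of symplectic immersions of $K$ is \emph{separated} if $H_s(p)\neq H_s(p')$ whenever $p\neq p'$ and $\psi_s(p)=\psi_s(p')$.
\end{definition}

The maps $\psi_s$ are injective on all sets of small enough diameter, so these triples $(s,p,p')$ form a compact set. A separated loop therefore has a \textit{gap}, meaning a number $\Delta>0$ with $|H_s(p)-H_s(p')|\geq\Delta$ for all such triples.

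\begin{lemma}\label{suspend}
If there is a separated loop $\psi_s\colon K\to V$, then $K\times[0,S]\times[0,1]$ embeds symplectically into $V\times\C$ for every $S$.
\end{lemma}

\begin{proof}
Choose $M>1/\Delta$. The map $(p,s,t)\mapsto(\psi_{Ms}(p),\,s,\,t-MH_{Ms}(p))$ is symplectic by the definition of $H$. If two points with $p\neq p'$ had the same image, then $|t-t'|\geq M\Delta>1$, which is impossible.
\end{proof}

The next lemma is a version of the main construction of \cite{Guth}. Let $Q=[-\delta/2,\delta/2]\times[0,R]$, with coordinates $(u,v)$ and with $R$ arbitrarily large.

\begin{lemma}\label{guthloop}
There is a separated loop $g_s\colon Q\to\T\setminus\{*\}$ with Hamiltonian $8\delta v$, such that $g_s(Q)\subset A$ for $|s|\leq\frac5{16}$, and $g_s(Q)\subset\Pi$ for $\frac3{16}\leq s\leq\frac{13}{16}$, and $g_s(Q)\subset A^\pm$ for $|s\mp\frac14|\leq\frac1{16}$.
\end{lemma}

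\begin{proof}
Let $f$ be a diffeomorphism of $\R/8\delta\Z$ that is the identity outside $(3\delta,5\delta)$, fixes $4\delta$, and has $f'(4\delta)>2R$. Set
\[ g_s(u,v)=\left(f(u+8\delta s),\ \frac{v}{f'(u+8\delta s)}\right).\]
This is a translation followed by a fixed symplectic immersion, so its Hamiltonian is $8\delta v$. Where the first coordinate is $4\delta$, the second lies in $[0,\frac12)$, so $*$ is avoided. Two distinct points with the same image have the same $u$, and hence different $v$. The inclusions are read off from the first coordinate.
\end{proof}

\begin{prop}\label{induct}
Let $k\geq1$, $S>0$ and $0<\epsilon<1$. There are rectangles $Q_2,\dots,Q_k$ of area greater than $S$ and a separated loop
\[ \psi_s\colon D(1)\times Q_2\times\dots\times Q_k\to D(2+\epsilon)^k\]
such that $\psi_s$ is equivariant for all $s$ near $0$.
\end{prop}

\begin{proof}
For $k=1$ take the constant loop at the inclusion. Suppose that $\psi_s\colon K\to D(2+\epsilon/2)^k$ is such a loop, with Hamiltonian $H_s$ and gap $\Delta$. Let $\delta=\epsilon/16$, and take $Q$ as above with $\delta R>S$. Choose a multiple $M$ of $4$ with $M\Delta>8\delta R$.

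We run $\psi$ at speed $M$ and $g$ at speed $1$. Choose short closed intervals $I_\pm$ about $\pm\frac14$ on which $\psi_{Ms}$ is equivariant and $g_s(Q)\subset A^\pm$. Their complement in $\R/\Z$ consists of an arc $I_0$ containing $0$ and an arc $I_{1/2}$ containing $\frac12$. For $s\in I_\pm$, let $\Phi_s$ be the family of Proposition \ref{charts}(c), parameterized to equal $\Theta$ near $I_0$ and $\Xi$ near $I_{1/2}$. Let $\Theta$, $\Xi$ and $\Phi_s$ act on the first and last factors of a product, and define $\widehat\psi_s$ on $K\times Q$ by
\[ \widehat\psi_s=\begin{cases}
\Theta\circ(\psi_{Ms}\times g_s), & s\in I_0,\\
\Phi_s\circ(\psi_{Ms}\times g_s), & s\in I_\pm,\\
(\psi_{Ms}\times\id)\circ\Xi\circ(\id\times g_s), & s\in I_{1/2}.
\end{cases}\]
The first line is defined because $2+\epsilon/2\leq3$. The second is defined because an equivariant $\psi_{Ms}$ keeps the first coordinate in $D(1)$. The third is defined because $\Xi$ does the same. The last two lines agree near the common endpoints of their intervals, since equivariant maps commute. Thus $\widehat\psi_s$ is a smooth loop of symplectic immersions. By Proposition \ref{charts}, its image lies in $D(2+\epsilon)^{k+1}$.

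It remains to check separation. Let $(p,q)\neq(p',q')$ have the same image, where $q=(u,v)$ and $q'=(u',v')$.

\textbf{Case 1: $s\in I_0\cup I_\pm$.} The outer map is injective, so $\psi_{Ms}(p)=\psi_{Ms}(p')$ and $g_s(q)=g_s(q')$. By (\ref{chain}), the values of the Hamiltonian at the two points differ by
\[ M\left(H_{Ms}(p)-H_{Ms}(p')\right)+8\delta(v-v').\]
If $p\neq p'$, this has absolute value at least $M\Delta-8\delta R>0$. If $p=p'$, it is nonzero by Lemma \ref{guthloop}.

\textbf{Case 2: $s\in I_{1/2}$.} The images of the two points under $\Xi\circ(\id\times g_s)$ have the form $(\tilde p,\zeta)$ and $(\tilde p',\zeta)$, with $\psi_{Ms}(\tilde p)=\psi_{Ms}(\tilde p')$. The values of the Hamiltonian differ by
\[ M\left(H_{Ms}(\tilde p)-H_{Ms}(\tilde p')\right)+8\delta(v-v').\]
If $\tilde p\neq\tilde p'$, this is nonzero as before. Otherwise the injectivity of $\Xi$ gives $p=p'$ and $g_s(q)=g_s(q')$, so $v\neq v'$.

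Finally, $\widehat\psi_s$ is equivariant for $s$ near $\frac12$, because $M/2$ is an integer. Shifting $s$ by $\frac12$ completes the induction.
\end{proof}

\begin{proof}[Proof of part (i) of the main theorem]
A closed disc embeds symplectically into any rectangle of larger area. Proposition \ref{induct} and Lemma \ref{suspend} therefore embed $D(1)\times D(S)^k$ into $D(2+\epsilon)^k\times\C$, for all $S$ and $\epsilon$. Scaling areas by $2/(2+\epsilon)$ shows that $D(1)\times\C^k\hookrightarrow D(2)^k\times\C$. To obtain (\ref{emb}), multiply by $\C^{n-k-1}$ and restrict.
\end{proof}

\section{A Lagrangian Torus}\label{torus}

We turn to the obstructions. In this section we are given $1\leq j\leq n$, numbers $b<2\kappa$, and a symplectic embedding
\begin{equation}\label{setup}
\phi\colon P=P(a_1,\dots,a_n)\to D(b)^j\times\C^{n-j},\qquad \kappa<a_1 .
\end{equation}
We do not normalize $a_1$ here. Include $D(b)$ in a sphere $S^2$ of area $2\kappa$, and replace each factor $\C$ by a large square torus. We then regard $\phi$ as an embedding into the closed manifold
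\[ X=(S^2)^j\times T^{2(n-j)}.\]
For $r$ in the open box $B=\prod_l(0,a_l)$, let $L_r$ be the image under $\phi$ of the product torus $\{\mu=r\}$. Put $\boldsymbol\kappa=(\kappa,\dots,\kappa)$ and $L=L_{\boldsymbol\kappa}$.

A class $\beta\in\pi_2(X,L)$ is the sum of a spherical class of multidegree $d\in\Z^j$ and a disc in $\phi(P)$ with boundary $\nu\in\Z^n=H_1(L)$. We write $\beta=(d,\nu)$. Its Maslov index is
\begin{equation}\label{maslov}
4\sum_id_i+2\sum_l\nu_l ,
\end{equation}
and its area is $\kappa/2$ times this index. So $L$ is monotone. For any tame almost-complex structure $J$, nonconstant $J$-holomorphic discs have area at least $\kappa$, and nonconstant spheres have area at least $2\kappa$.

We recall the standard count of discs; see \cite{BC,Laz,FOOO}. Give $L$ its standard orientation and spin structure. Discs of index $2$ have minimal area, so they are simple and cannot bubble. For generic tame $J$, those in class $\beta$ with one boundary marked point form a closed oriented $n$-manifold $\mathcal M(\beta)$. The degree $n_\beta$ of the evaluation map $\mathcal M(\beta)\to L$ does not depend on $J$, and it vanishes for all but finitely many $\beta$.

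\begin{definition}
The \emph{potential} of $L$ is the Laurent polynomial
\[ W(t,y)=\sum_{\beta=(d,\nu)\text{ of index }2}n_\beta\,t^dy^\nu\]
in the variables $t_1,\dots,t_j$ and $y_1,\dots,y_n$. We write $W_1(y)$ for its value at $t=(1,\dots,1)$.
\end{definition}

Let $\CT$ denote the constant term with respect to $y$, and let $w_j=\sum_{i=1}^j(y_i+y_i^{-1})$.

\begin{thm}\label{ct}
For every $\ell\geq0$ we have $\CT(W_1^\ell)=\CT(w_j^\ell)$.
\end{thm}

For $j=n$ this is a case of Tonkonog's quantum periods theorem \cite{Tonk}. That theorem assumes that $[\omega]$ is proportional to $c_1$, which fails on our torus factors. We give a direct proof, by a different method, in section \ref{ctproof}.

The size of $P$ restricts the monomials of $W$. This principle appears in \cite{EGM,STV}, and the argument below is the device known as Fukaya's trick \cite{Fuk}.

\begin{lemma}\label{trick}
For every $r\in B$ there is a diffeomorphism $F$ of $X$ with $F(L)=L_r$, such that some almost-complex structure is tamed by both $\omega$ and $F^*\omega$, and
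\begin{equation}\label{newarea}
\int_\beta F^*\omega=\int_\beta\omega+\nu\cdot(r-\boldsymbol\kappa)\qquad\text{for all }\beta=(d,\nu).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $e=r-\boldsymbol\kappa$ is nonzero. The segment from $\boldsymbol\kappa$ to $r$ extends slightly past both ends within $B$. So there is a compactly supported function $g$ on $B$ with $g(\boldsymbol\kappa)=1$ and $\partial_eg>-1$. In the coordinates given by $\phi$, let $F(\mu,\theta)=(\mu+g(\mu)e,\theta)$, and extend $F$ by the identity. Then $F^*\omega=\omega+d(g\,e\cdot d\theta)$, and Stokes' theorem gives (\ref{newarea}).

For $\eta>0$, choose linear symplectic coordinates $(\mu',\theta')$ with $\theta_1'=\eta^{-1}e\cdot\theta$ and $\partial_{\mu_1'}=\eta^{-1}\partial_e$, the other coordinates being independent of $\eta$. Then
\[ F^*\omega=(1+\partial_eg)\,d\mu_1'\wedge d\theta_1'+\sum_{l>1}d\mu_l'\wedge d\theta_l'+\eta\sum_{l>1}\frac{\partial g}{\partial\mu_l'}\,d\mu_l'\wedge d\theta_1' .\]
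For small $\eta$, this form tames the standard complex structure of these coordinates. Extend that structure from a neighborhood of the support of $F$ to an $\omega$-compatible structure on $X$.
\end{proof}

\begin{lemma}\label{support}
Suppose that $\beta=(d,\nu)$ has index $2$ and $n_\beta\neq0$. Then either $\nu$ is a standard basis vector, or all $\nu_l\leq0$, the sum $\sum|\nu_l|$ is odd, and
\begin{equation}\label{budget}
\sum_l(a_l-\kappa)|\nu_l|\leq\kappa .
\end{equation}
In particular, if $a_l>2\kappa$, then the only monomial of $W_1$ that can involve $y_l$ is $y_l$ itself.
\end{lemma}

\begin{proof}
Taming is an open condition, so the structure in Lemma \ref{trick} may be taken generic. The class $\beta$ then has a holomorphic representative, and $\kappa+\nu\cdot(r-\boldsymbol\kappa)>0$ by (\ref{newarea}). Let $r_l\to0$ where $\nu_l>0$, and $r_l\to a_l$ where $\nu_l<0$. We obtain
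\[ \kappa\sum_{\nu_l>0}\nu_l+\sum_{\nu_l<0}(a_l-\kappa)|\nu_l|\leq\kappa .\]
As all $a_l>\kappa$, this gives the two alternatives. The parity comes from (\ref{maslov}).
\end{proof}

\section{Analysis of the Potential}\label{analysis}

We first show that the constant terms in Theorem \ref{ct} cannot be produced with fewer than $j$ variables. The idea of bounding a number of variables by local monodromy is used by Harder and Kramer-Miller \cite{HKM} for diagonals of rational functions.

\begin{prop}\label{variables}
Let $f$ be a complex Laurent polynomial in $m$ variables, and let $j\geq1$. If $\CT(f^\ell)=\CT(w_j^\ell)$ for all $\ell\geq0$, then $m\geq j$.
\end{prop}

\begin{proof}
It is enough to prove the weaker bound $m\geq j-1$ for all $f$ and $j$. Indeed, by the binomial theorem $f(y)+f(y')$ satisfies the hypothesis with $2m$ and $2j$, and $2m\geq2j-1$ implies $m\geq j$.

For large $|c|$ put
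\[ G(c)=\sum_{\ell\geq0}\frac{\CT(f^\ell)}{c^{\ell+1}}=\frac1{(2\pi i)^m}\int_{|y_1|=\dots=|y_m|=1}\Omega_c,\qquad \Omega_c=\frac{dy_1\wedge\dots\wedge dy_m}{y_1\cdots y_m\,(c-f)} .\]
For $c$ outside a finite set, the varieties $U_c=\{y\in(\C^*)^m : f(y)\neq c\}$ form the complement of a relative normal crossing divisor in a smooth projective family. By a \textit{period} we mean the integral of $\Omega_c$ over a locally constant class in $H_m(U_c;\C)$. Linear combinations and analytic continuations of periods are periods.

The Gauss--Manin connection on $H^m(U_c)$ has regular singularities, and its local monodromies are quasi-unipotent with Jordan blocks of size at most $m+1$ (\cite{Katz}, \S14, in particular Theorem 14.3). Near infinity, a period is therefore a finite sum of terms $c^\alpha(\log c)^ph(1/c)$, with $\alpha\in\Q$, $0\leq p\leq m$ and $h$ holomorphic at $0$. So every nonzero period is asymptotic, as $c\to+\infty$, to
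\begin{equation}\label{asymp}
C\,c^\alpha(\log c)^p\qquad\text{with }C\neq0\text{ and }0\leq p\leq m.
\end{equation}

We now exhibit a period with $p=j-1$. By hypothesis,
\[ G(c)=\frac1{(2\pi)^j}\int_{[-\pi,\pi]^j}\frac{d\tau}{c-2\sum\cos\tau_i}.\]
Let $\rho$ be the density of the push-forward of $d\tau$ under $2\sum\cos\tau_i$. Substitute $x_i=2\sin(\tau_i/2)$, so that $2\cos\tau_i=2-x_i^2$. For $0<s<4$ this gives
\[ \rho(2j-s)=\tfrac12s^{j/2-1}E(s),\qquad E(s)=\int_{S^{j-1}}\prod_{i=1}^j\left(1-s\xi_i^2/4\right)^{-1/2}d\xi .\]
On this interval $\rho$ is a constant multiple of the jump of $G$ across the real axis, so it is a period. The function $E$ is holomorphic on $\C\setminus[4,\infty)$. Continuing to negative $s$, we find that
\[ \rho_+(c)=\tfrac12(c-2j)^{j/2-1}E(2j-c),\qquad c>2j,\]
is a period too. The substitution $x_i=2\sinh(\tau_i/2)$ shows that
\[ \int_{2j}^c\rho_+=\operatorname{vol}\left\{\tau\in\R^j : 2\sum\cosh\tau_i\leq c\right\}\sim(2\log c)^j .\]
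In (\ref{asymp}) this forces $\alpha=-1$ and $p=j-1$. Hence $j-1\leq m$.
\end{proof}

Suppose now that (\ref{emb}) exists. Put $a_l=a_k$ for $k<l\leq n$, and then multiply all the $a_l$ by a number slightly less than $1$. This gives a symplectic embedding $\phi$ of the closed polydisc $P(a_1,\dots,a_n)$ into $P(b_1,\dots,b_k)\times\C^{n-k}$, and it preserves the strict inequalities assumed below.

\begin{proof}[Proof of part (ii) of the main theorem]
Assume that $b_j<\min(a_j,2a_1)$, and choose $\kappa$ with $b_j<2\kappa<\min(a_j,2a_1)$. We are in the situation (\ref{setup}) with $b=b_j$. By Lemma \ref{support},
\[ W_1=f(y_1,\dots,y_{j-1})+\sum_{l\geq j}c_ly_l\]
for a Laurent polynomial $f$ and constants $c_l$. The last sum contributes nothing to $\CT(W_1^\ell)$. Theorem \ref{ct} then gives $\CT(f^\ell)=\CT(w_j^\ell)$ for all $\ell$, contrary to Proposition \ref{variables}.
\end{proof}

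For (iii) we bound a displacement energy, following the method of \cite{FOOOdisp}. Let $\Lambda_0$ be the Novikov ring over $\C$, with formal variable $T$.

\begin{thm}\label{fooo}(Fukaya, Oh, Ohta and Ono)
Let $L'$ be a Lagrangian torus in a closed symplectic manifold. Suppose that, for some tame almost-complex structure, nonconstant spheres have Chern number at least $2$, nonconstant discs have Maslov index at least $2$, and the discs of index $2$ are regular, with counts $n_\beta$. Let $\chi\colon H_1(L')\to\C^*$ be a homomorphism.
\begin{itemize}
\item[(a)] The Floer cohomology of $(L',\chi)$ over $\Lambda_0$ is defined, and is computed by a differential $\mathfrak m_1$ on $H^*(L';\Lambda_0)$. This differential obeys the Leibniz rule for a unital product $\mathfrak m_2$, which agrees up to sign with the cup product modulo the maximal ideal. For $\xi\in H^1(L')$,
\[ \mathfrak m_1(\xi)=\pm\sum_\beta n_\beta\,\xi(\partial\beta)\,\chi(\partial\beta)\,T^{\omega(\beta)}\cdot1 .\]
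\item[(b)] If this cohomology has a direct summand $\Lambda_0$, or $\Lambda_0/T^{E}\Lambda_0$ with $E\geq h$, then the displacement energy of $L'$ is at least $h$.
\end{itemize}
\end{thm}

For (a) see \cite{FOOO} and \cite{FOOOtoric}, \S2 and the appendix. Part (b) follows from Theorem J of \cite{FOOO}, with the proof as corrected in \cite{FOOOdisp}.

\begin{proof}[Proof of part (iii) of the main theorem]
Assume that $b_j<\min(2a_1,a_1+a_2/2)$ and $b_{j+1}<h<a_{j+1}$. Choose $\kappa$ with
\[ b_j<2\kappa<\min(2a_1,\ a_1+a_2/2,\ a_{j+1}).\]
Consider a monomial $y^\nu$ of $W$ with $\sum|\nu_l|\geq3$. If it involved some $y_l$ with $l\geq2$, then (\ref{budget}) would give $2a_1+a_2\leq4\kappa$, which is false. By Lemma \ref{support}, every monomial therefore involves just one of the $y_l$, and
\[ W_1=\sum_{l\leq j}f_l(y_l)+\sum_{l>j}c_ly_l ,\]
where the $f_l$ are Laurent polynomials without constant term.

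Each $f_l$ has both positive and negative exponents. Otherwise we could delete $f_l$ and the last sum without changing any $\CT(W_1^\ell)$, contrary to Theorem \ref{ct} and Proposition \ref{variables}. Hence $f_l'$ has a zero $\chi_l\in\C^*$. Put $\chi_l=1$ for $l>j$.

Apply Lemma \ref{trick} to the point $r$ with $r_l=\kappa$ for $l\leq j$ and $r_l=h$ for $l>j$. Let $J$ be generic and tamed by both forms. Then $F_*J$ is $\omega$-tame, and $F$ identifies the $J$-curves for $L$ with the $F_*J$-curves for $L_r$. So Theorem \ref{fooo} applies to $L_r$, with the same counts $n_\beta$ and with areas given by (\ref{newarea}). We find
\[ \mathfrak m_1(d\theta_l)=\pm\chi_lf_l'(\chi_l)T^\kappa=0\quad(l\leq j),\qquad \mathfrak m_1(d\theta_l)=\pm c_lT^h\quad(l>j).\]
The unit and the iterated $\mathfrak m_2$-products of the $d\theta_l$ span $H^*(L_r;\Lambda_0)$, since they do so modulo the maximal ideal. By the Leibniz rule, $\mathfrak m_1$ is divisible by $T^h$. As $\Lambda_0$ is a valuation ring, the complex is a sum of copies of $\Lambda_0$ with zero differential and of pieces $T^E\colon\Lambda_0\to\Lambda_0$, and here every $E\geq h$. Thus $L_r$ has displacement energy at least $h$.

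On the other hand, $L_r$ projects into $D(b_{j+1})$ in factor number $j+1$. If the torus factors of $X$ were chosen large enough, a Hamiltonian on that factor displaces $L_r$ with energy less than $h$. This is a contradiction.
\end{proof}

\section{The Proof of Theorem \ref{ct}}\label{ctproof}

We derive a differential equation for $\CT(e^W)$ from discs of index $2$ and $4$. The moduli spaces are of the kind used in \cite{BC} for the action of quantum homology.

Fix $i\leq j$, and let $\mathcal D=t_i\,\partial/\partial t_i$. For a vector field $V=\sum_lV^l\,y_l\partial_{y_l}$ with Laurent polynomial coefficients, put $\Div V=\sum_ly_l\partial_{y_l}V^l$. A divergence has no constant term.

\begin{prop}\label{qde}
There is such a vector field $V$ with
\begin{equation}\label{ids}
\Div V=\mathcal D^2W\qquad\text{and}\qquad(\mathcal DW)^2=V(W)+t_i .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: the moduli spaces.} Fix a generic $J$, a generic point $p\in L$, and generic distinct points $q,q'\in S^2\setminus D(b)$. Let $Y,Y'\subset X$ be the preimages of $q,q'$ under projection to the $i$th sphere. Then $L$, $Y$ and $Y'$ are pairwise disjoint, and a class $(d,\nu)$ has intersection number $d_i$ with each of $Y$ and $Y'$.

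To deal with multiple covers, we let the almost-complex structure depend on the point $\zeta$ of the unit disc. Choose families $J'_\zeta$ and $J''_\zeta$ of tame structures that equal $J$ for $|\zeta|\geq\frac12$. Let $m_r$ be the automorphism of the disc that fixes $\pm1$ and sends $r$ to $0$. Choose a smooth tame family $J_{r,\zeta}$, $r\in[0,1)$, equal to $J$ near the boundary circle. For $r$ near $1$ we require it to equal $J'_\zeta$ on $\{|\zeta|\leq\frac12\}$, to equal $J''_{m_r(\zeta)}$ on $\{|m_r(\zeta)|\leq\frac12\}$, and to equal $J$ elsewhere. Define
\[ \mathcal N(\beta)=\left\{(r,u) :\ 0<r<1,\ \ \bar\partial_{J_{r,\zeta}}u=0,\ \ [u]=\beta,\ \ u(0)\in Y,\ \ u(r)\in Y'\right\},\]
with evaluation map $e(r,u)=u(1)\in L$.

All these discs are nonconstant. For generic families, the usual transversality argument for domain-dependent structures (\cite{MSal}, \S6.7) therefore applies to them and to their evaluation maps. In particular, $\mathcal N(\beta)$ is an oriented manifold of dimension $n-1$ when $\beta$ has index $2$, and of dimension $n+1$ when $\beta$ has index $4$. We choose the families so that all the incidence conditions below are transverse as well.

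\textbf{Step 2: index $2$.} In this case $\mathcal N(\beta)$ is compact. Indeed, there is not enough area for a sphere bubble. A disc component carrying one of the interior marked points is nonconstant, which rules out disc bubbles and the limit $r\to1$. The limit $r\to0$ is ruled out by $Y\cap Y'=\emptyset$. The same argument in a one-parameter family shows that $e_*[\mathcal N(\beta)]\in H_{n-1}(L)$ can be computed with the constant family $J$, for which all these discs are simple.

For $\gamma\in H_1(L)=\Z^n$, let $V_\beta(\gamma)=\sum_lV_\beta^l\gamma_l$ be the intersection number $\gamma\cdot e_*[\mathcal N(\beta)]$. Set
\[ V=\sum_{\beta=(d,\nu)\text{ of index }2}t^dy^\nu\sum_lV^l_\beta\,y_l\partial_{y_l}.\]
This sum is finite by Gromov compactness.

For the constant family, $S^1\times\mathcal N(\beta)$ is the space of discs with one boundary marked point, one interior point on $Y$ and one interior point on $Y'$. We fix the convention for orienting $\mathcal N(\beta)$ by this identification. Forgetting the interior points gives a map of degree $d_i^2$ to $\mathcal M(\beta)$. So the map
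\[ S^1\times\mathcal N(\beta)\to L,\qquad(\zeta,r,u)\mapsto u(\zeta),\]
has degree $d_i^2n_\beta$. A map to a torus is determined up to homotopy by its effect on $H_1$. This one is therefore homotopic to the sum of $e$ and a loop in class $\nu$, and that sum has degree $V_\beta(\nu)$. Hence $V_\beta(\nu)=d_i^2n_\beta$, which is the first identity in (\ref{ids}).

\textbf{Step 3: index $4$.} Now $e^{-1}(p)\subset\mathcal N(\beta)$ is an oriented $1$-manifold. The total area is $2\kappa$, so a nodal limit has either two nonconstant discs of index $2$, or one nonconstant sphere and no nonconstant disc. We list the ends and count them with weight $t^dy^\nu$, summing over all $\beta$ of index $4$.
\begin{itemize}
\item Suppose $r\to1$. The limit is a $J''$-disc $u''$ and a $J'$-disc $u'$, with
\[ u''(1)=p,\qquad u''(0)\in Y',\qquad u'(1)=u''(-1),\qquad u'(0)\in Y.\]
Deforming to the constant family shows that, in a class $\beta'=(d',\nu')$, the discs with center on $Y$ or $Y'$ and prescribed value at $1$ have signed count $d_i'n_{\beta'}$. These ends contribute $(\mathcal DW)^2$.

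\item Suppose $r$ converges in $(0,1)$. The principal component lies in some $\mathcal N(\beta')$ of index $2$, and there is one $J$-holomorphic disc bubble, in a class $\beta''=(d'',\nu'')$. Generically $p\notin e(\mathcal N(\beta'))$, so the bubble is attached at $1$ and carries the boundary marked point. There are $n_{\beta''}$ discs through $p$, and the boundary of each meets $e(\mathcal N(\beta'))$ a total of $V_{\beta'}(\nu'')$ times, counted with signs. These ends contribute $V(W)$.

\item Suppose $r\to0$. Since $Y\cap Y'=\emptyset$, a nonconstant sphere bubbles off at $0$, and the disc is constant at $p$. The sphere has Chern number $2$, so it is simple, and it has marked points on $p$, $Y$ and $Y'$. The count of these spheres is a Gromov--Witten invariant, which we may compute with the product complex structure. Only the $i$th factor sphere through $p$ qualifies. These ends contribute $t_i$.
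\end{itemize}
By gluing, each listed configuration is the limit of exactly one end. In the last case this holds because $r>0$ confines the complex gluing parameter to a ray. In each case the boundary orientation differs from the fiber product orientation by a sign that depends only on $n$ and on the type of degeneration (\cite{FOOO}, Chapter 8). Consequently
\begin{equation}\label{signs}
(\mathcal DW)^2=\varepsilon_1V(W)+\varepsilon_2t_i ,
\end{equation}
with signs $\varepsilon_1,\varepsilon_2$ that do not depend on $\phi$.

\textbf{Step 4: the signs.} Let $\phi$ be the inclusion of a cube of width between $\kappa$ and $2\kappa$, and use the product complex structure. All discs and spheres are then regular, and by \cite{CO} the potential is
\[ W^{\mathrm{std}}=\sum_{l=1}^ny_l+\sum_{l=1}^jt_l/y_l .\]
The only class of index $2$ with $\mathcal N(\beta)\neq\emptyset$ is that of $t_i/y_i$, and $e$ identifies this space with a subtorus on which $\theta_i$ is constant. By step 2, $V=-(t_i/y_i)\,y_i\partial_{y_i}$. Equation (\ref{signs}) reads
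\[ t_i^2/y_i^2=\varepsilon_1\left(t_i^2/y_i^2-t_i\right)+\varepsilon_2t_i ,\]
so $\varepsilon_1=\varepsilon_2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ct}]
Write $\CT(e^W)=\sum_dC_d\,t^d$. By (\ref{maslov}), only the power $W^\ell$ with $\ell=2\sum d_i$ contributes to $C_d$. Thus $C_0=1$, and $C_d=0$ for every other $d$ with $\sum d_i\leq0$. By (\ref{ids}),
\[ (\mathcal D^2-t_i)e^W=\left(\Div V+V(W)\right)e^W=\Div(e^WV).\]
Taking constant terms gives $d_i^2C_d=C_{d-e_i}$ for all $d$ and $i$, where $e_i$ is the $i$th basis vector. These relations determine every $C_d$, by induction on $\sum d_i$. They also hold for $W^{\mathrm{std}}$, so $\CT(W^\ell)=\CT((W^{\mathrm{std}})^\ell)$ for all $\ell$. At $t=(1,\dots,1)$ the right side equals $\CT(w_j^\ell)$.
\end{proof}

\section{The Remaining Cases}\label{remaining}

Part (i) can be applied to some of the factors while the others are simply included. This gives a wider sufficient condition.

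\begin{cor}\label{product}
The embedding (\ref{emb}) exists if there are a permutation $\tau$ of $\{1,\dots,k\}$ and an integer $0\leq l\leq k$ such that $a_{\tau(i)}\leq b_i$ for all $i\leq l$ and, when $l<k$, also $2a_{\tau(l+1)}\leq b_{l+1}$.
\end{cor}

\begin{proof}
Include $D(a_{\tau(i)})$ in $D(b_i)$ for $i\leq l$. If $l=k-1$, include the last disc as well. If $l<k-1$, apply (i), scaled by $a_{\tau(l+1)}$, to the remaining factors.
\end{proof}

This condition is also necessary in the ranges of Corollary \ref{complete}. We do not know whether it is necessary in general. The first case that our results leave undecided is
\[ P(1,1,x)\times\C\hookrightarrow P(b,b,c)\times\C,\qquad\tfrac32\leq b<2\leq c<x .\]
In the proof of (iii), the hypothesis $b_j<1+a_2/2$ was needed only to find a critical point of $W_1$ in the variables $y_1,\dots,y_j$. We have not been able to find such a point under the hypothesis $b_j<2$ alone. A closely related question, whether every monotone torus in a closed monotone toric manifold has nonzero Floer cohomology for some local system, is recorded as open in \cite{Fpack}.

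\end{document}
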